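\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tl}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\QED}{\hfill$\Box$\par\medskip}

\begin{document}
\begin{center}
{\large\bf Charge Sharpening for the Monitored Exclusion Process}
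\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A symmetric exclusion process on the $d$-dimensional lattice is watched by an
observer who reads each occupation number with probability $p$ at each time.
This is the basic model of charge sharpening in monitored quantum circuits.
For small $p$ it has been predicted to have a fuzzy phase, in which no use of
the readings counts the particles much faster than plain averaging. We prove
this for every $d\ge2$ and every density. On a torus of side $L$, counting
takes a time of order $L^d$ for small $p$, against $O(\log L)$ for large $p$.
We also show that for small $p$ an infinite record does not decide whether one
particle was added at the origin, whereas for $d=1$ it always does. The proof
writes a likelihood ratio as the total mass of a linear system and bounds its
variance by an integrated replica overlap.
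\end{abstract}

\tableofcontents

\section{Introduction}
Throughout, $\N=\{0,1,2,\dots\}$ and $e_1,\dots,e_d$ is the standard basis of
$\R^d$. The norm $|x|$ is the maximum norm, and $|x|_1$, $|x|_2$ are the
$\ell^1$- and $\ell^2$-norms. We put $Q(z,a)=z+[-a,a]^d$ and
$\langle f,g\rangle=\sum_xf_xg_x$. The letters $c,C$ denote positive non-random
constants, whose values may change from line to line.

\medskip
Particles are stirred at random on a lattice. An observer knows neither their
number nor the stirring, but after each step every site is shown to the
observer with probability $p$. How long does it take to count the particles?
This question arose in the study of monitored quantum circuits with a conserved
charge \cite{AZC22}, where it is called \emph{charge sharpening}. Simulations
and replica field theory \cite{AZC22,BAG22,BAP22,GMV25,NJ25} predict a
transition between two phases.
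\begin{description}
\item[i)] For small $p$, the best estimator is no better, up to a constant,
than the average of the readings. The counting time is proportional to the
volume. This is the \emph{fuzzy phase}.
\item[ii)] For large $p$, the conservation law fills the gaps in the record.
The counting time is at most logarithmic in the volume. This is the
\emph{sharp phase}.
\end{description}
The sharp phase follows from a percolation argument \cite{AZC22}. The fuzzy
phase is a statement about all estimators at once, and as far as we know its
existence has not been proved in any dimension. We prove it for all $d\ge2$,
with the predicted orders of magnitude (Theorem \ref{T:main}). The case $d=1$,
where a transition of Kosterlitz--Thouless type is predicted \cite{BAG22},
is not settled here.

Our proof has a parallel in the work of Nagahata and Yoshida \cite{NY10} on linear
systems. The total mass of such a system, suitably normalized, is a martingale.
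They show that its fate is decided by the time integral of the replica overlap.
Building on \cite{CH02}, they control the overlap through the Doob decomposition
of a two-replica functional whose kernel is a Green function. A large Green
function forces localization. A small one gives regular growth, through a
kernel of the form $1+cG$; see the remarks in \cite[Section 1.3]{NY10} and
\cite[Chapter IX]{Lig85}.

We prove a similar overlap bound for the likelihood ratio for one additional particle, which
we express as the total mass of a linear system. For $d=2$ the Green function
of that particle is infinite, and the systems of \cite{NY10} then lose their
mass however weak the noise is. We get around this by steering the particle
along a random route whose Green function is finite. The steering is almost
invisible, because the particle can be confused with the others.

The routes come from the theory of unpredictable paths \cite{BPP98,HM98}. Such
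paths have been used in detection problems \cite{ACHZ08}, in group
synchronization \cite{AMM18,GS22} and, closest to our purpose, to hide a missing
point in a perturbed lattice \cite{PS14}. In those works the noise along the
path is independent. Here it is supplied by the exclusion process itself, and
it disappears wherever the particle crosses an empty region. For the related
problem of tracking a single diffusing target, see \cite{MN26}.

\subsection{The model}
Let $\Lambda$ be $\Z^d$ or the torus $(\Z/L\Z)^d$ with $L$ even. For $t\ge1$,
define $i(t)\in\{1,\dots,d\}$ by $t\equiv2i(t)-1$ or $2i(t)$ modulo $2d$.
The \emph{gates of layer $t$} are the pairs
\[
\{x,x+e_{i(t)}\},\qquad x_{i(t)}\equiv t \pmod 2 .
\]
They partition $\Lambda$. Each gate tosses a fair coin to decide whether its
two sites are exchanged, and $\sigma_t$ is the resulting permutation of
$\Lambda$. Fix $\rho,p\in(0,1)$. Let $\eta_{0,x}$ be Bernoulli variables with
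mean $\rho$, and let $r_{t,x}$, $t\ge1$, be Bernoulli variables with mean $p$.
All these variables and coins are independent. The configuration evolves by
\[
\eta_{t,\sigma_t(x)}=\eta_{t-1,x},
\]
and $(t,x)$ is \emph{read} if $r_{t,x}=1$. The record up to time
$T\le\infty$ is
\[
\cY_T=\sigma\big(r_{t,x},\ r_{t,x}\eta_{t,x}\ ;\ 1\le t\le T,\ x\in\Lambda\big).
\]
We let $\cF_t$ be generated by $\eta_0$ and by the coins and the variables $r$
up to time $t$. The trajectory $X_t=\sigma_t\circ\dots\circ\sigma_1(x)$ is the
\emph{label} started at $x$. It is a \emph{particle} if $\eta_{0,x}=1$.

The following two situations are covered by the model.

\smallskip\noindent$\bullet$ {\bf Monitored quantum circuits:}
Put a qubit at each site. Let each gate apply an independent Haar distributed
unitary that conserves the number of ones, and measure each qubit with
probability $p$ after each layer. Averaging over one such unitary removes the
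coherences and gives equal weight to $01$ and $10$. So if the unitaries are not
disclosed, the outcomes have exactly the law above \cite{BAP22}. In
\cite{AZC22} the same model is derived for disclosed unitaries, in the limit
where each site also carries a large neutral degree of freedom.

\smallskip\noindent$\bullet$ {\bf Weak measurements:}
Suppose that every site reports at every time an outcome with law $\lambda_0$
or $\lambda_1$, according to its occupation. If these laws are within total
variation distance $p$, then $\lambda_j=(1-p)\lambda+p\lambda_j'$ with a common
$\lambda$. The outcomes can thus be simulated from $\cY_T$, and all our lower
bounds apply to them.

\subsection{The fuzzy and sharp phases}
We measure the ignorance of the observer in three ways. On the torus, let
$N=\sum_x\eta_{0,x}$ and
\[
V_L(T)=E[\Var(N\,|\,\cY_T)],\qquad T_L=\min\{T\ ;\ V_L(T)\le1/2\}.
\]
We call $T_L$ the \emph{sharpening time}. On $\Z^d$, let
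$\cF_0'=\sigma(\eta_{0,x}\,;\,x\ne0)$, fix a compactly supported Lipschitz
function $f\not\equiv0$ on $\R^d$, and set, for $\ell\ge1$,
\[
\theta=E[\Var(\eta_{0,0}\,|\,\cY_\infty\vee\cF_0')],\qquad
S(\ell)=E\Big[\Var\Big(\sum_xf(x/\ell)\eta_{0,x}\,\Big|\,\cY_\infty\Big)\Big].
\]
Thus $\theta>0$ means that the record cannot decide whether a particle was
placed at the origin, even if the rest of $\eta_0$ is known. The quantity
$S(\ell)$ measures the density fluctuations that remain unresolved at
wavelength $\ell$.

Erasing readings at random lowers $p$, so all these quantities are
non-increasing in $p$. Also, $V_L(T)$ is non-increasing in $T$. We define
\[
p_c=\sup\{p\ ;\ \theta>0\},\qquad\sup\emptyset=0.
\]
Upper bounds only require an estimator, and we collect them first.

\begin{proposition}\label{P:upper}
\begin{description}
\item[a)] For all $d\ge1$ and all $p$, we have $V_L(T)\le L^d/(pT)$ and
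$S(\ell)\le C\ell^{d-1}/p$. If $d=1$, then $\theta=0$.
\item[b)] If $p>2/3$, then $V_L(T)\le L^{3d}(3(1-p))^T$, $\theta=0$ and
$S(\ell)\le C\ell^{d-2}$.
\end{description}
\end{proposition}
Proof: a) Given the process $\eta$, the estimator
$(pT)^{-1}\sum_{t=1}^T\sum_xr_{t,x}\eta_{t,x}$ has mean $N$ and variance at most
$N/(pT)$. This proves the first bound.

Let $\phi$ be finitely supported on $\N\times\Z^d$, and let $\cE(\phi)$ be the
sum of its squared differences along nearest-neighbor edges. Let $\bar\phi_t$ be
the average of $\phi_t$ over each gate of layer $t$, and
$\psi_t=\bar\phi_t-\phi_{t-1}$. The Doob decomposition of
$\langle\phi_t,\eta_t\rangle$ gives
\[
-\langle\phi_0,\eta_0\rangle=\sum_{t\ge1}\langle\psi_t,\eta_{t-1}\rangle
+\sum_{t\ge1}D_t,
\]
where the $D_t$ are martingale differences with $\sum_tE[D_t^2]\le\cE(\phi)$.
Moreover $\sum_t\langle\psi_t,\psi_t\rangle\le C\cE(\phi)$. On the right-hand
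side, drop the $D_t$, replace $\eta_{0,x}$ by $\rho$, and replace $\eta_{t,x}$
by $r_{t,x}\eta_{t,x}/p$ for $t\ge1$. The error of this estimator shows that
\[
E[\Var(\langle\phi_0,\eta_0\rangle\,|\,\cY_\infty)]\le C\cE(\phi)/p .
\]
The choice $\phi_t(x)=f(x/\ell)(1-t/\ell)^+$ bounds $S(\ell)$. If $\phi_0(0)=1$,
the left-hand side is at least $\theta$. For $d=1$ the infimum of $\cE(\phi)$
over such $\phi$ is zero, because $\N\times\Z$ is recurrent.

b) For each unread $(t,x)$ with $t\ge1$, join the gates of layers $t$ and $t+1$
that contain $x$ by an edge. Sum the conservation law over a finite cluster of
this graph. The unread points cancel, so the readings on the boundary of the
cluster determine the number of particles that enter it at time $0$.

A given gate of layer $1$ starts a self-avoiding path of $T$ edges with
probability at most $(3(1-p))^T$. If no gate of layer $1$ on the torus does,
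then $\cY_T$ determines $N$. This gives the bound on $V_L$. On $\Z^d$ the
clusters are finite, so $\theta=0$. Finally, let $x^*$ be the lexicographically
first site whose gate of layer $1$ lies in the same cluster as that of $x$. Then
$\sum_xf(x^*/\ell)\eta_{0,x}$ is $\cY_\infty$-measurable, and $x^*$ depends only
on $r$. Since $|x-x^*|$ has an exponential tail,
$S(\ell)\le E\sum_x(f(x/\ell)-f(x^*/\ell))^2\le C\ell^{d-2}$.
\QED

\subsection{Results}
Our main result says that, for small $p$, the linear estimators in
Proposition \ref{P:upper}(a) cannot be improved by more than a constant factor.

\begin{theorem}\label{T:main}
Let $d\ge2$ and $\rho\in(0,1)$. There are $p_0>0$ and $c>0$ such that the
following hold for all $p\le p_0$.
\begin{description}
\item[a)] $\theta\ge c$.
\item[b)] $V_L(T)\ge cL^d/T$ for all large even $L$ and all $1\le T\le cL^d$.
\item[c)] $S(\ell)\ge c\,\ell^{d-1}$ for all large $\ell$.
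\end{description}
Here $p_0$ depends only on $d$ and $\rho$, while $c$ may also depend on $f$.
\end{theorem}
Together with Proposition \ref{P:upper}, this gives the transition.

\begin{corollary}
We have $p_c=0$ for $d=1$, and $0<p_c\le2/3$ for $d\ge2$. For $d\ge2$, as
$L,\ell\to\infty$,
\[
\begin{array}{lll}
T_L\asymp L^d, & S(\ell)\asymp\ell^{d-1} & \mbox{if }p\le p_0,\\[2pt]
T_L=O(\log L),\quad & S(\ell)=O(\ell^{d-2})\quad & \mbox{if }p>2/3 .
\end{array}
\]
\end{corollary}

\noindent{\bf Remarks:}
{\bf 1)} The two orders of $S(\ell)$ correspond to a conditional structure
factor of order $|k|$ and $|k|^2$ at small wave number $k$, as predicted in
\cite{BAG22}.\\
{\bf 2)} We do not prove that the first behavior holds for all $p<p_c$, or the
second for all $p>p_c$. The value of $p_0$ is not explicit.\\
{\bf 3)} For $d=1$, the identity $\theta=0$ does not exclude a fuzzy phase in
the sense of parts (b) and (c). That question stays open. So does the
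corresponding question for quantum circuits of finite local dimension whose
unitaries are disclosed to the observer.

\subsection{Description by a linear system}
For $x,y$ in the same gate $g$ of layer $t$, we set
\[
K_t(x,y)=\frac{\eta_{t-1,x}\,\eta_{t,y}}{\sum_{u\in g}\eta_{t-1,u}},\qquad
A_t(x,y)=K_t(x,y)\,\frac{1-r_{t,y}}{1-p},
\]
with $0/0=0$. Both are zero for other pairs $x,y$. The linear system
$\zeta_t=\zeta_{t-1}A_t$ describes a mass carried by the particles. It is shared
equally when two particles meet, erased when it is read, and otherwise
multiplied by $1/(1-p)$. On $\{\eta_{t-1,x}=1\}$,
\begin{equation}\label{E:mean}
\sum_yK_t(x,y)=1,\qquad E[A_t(x,y)\,|\,\cF_{t-1}]=1/2\quad\mbox{for }y\in g.
\end{equation}
Given the processes $\eta$ and $r$, the coins of the gates that hold exactly one
particle are determined, and the other coins remain independent and fair. Hence
\begin{equation}\label{E:cond}
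\mbox{given $\eta$ and $r$, a particle is a Markov chain with kernels $K_t$.}
\end{equation}

A \emph{path} is a sequence $\pi=(\pi_0,\dots,\pi_T)$ such that $\pi_{t-1}$ and
$\pi_t$ lie in a common gate of layer $t$. Its weight is
\[
Z_\pi^+=\frac{\eta_{0,\pi_0}}{\rho}\prod_{t=1}^T2A_t(\pi_{t-1},\pi_t).
\]
We define $Z_\pi^-$ in the same way, with $1-\eta$ and $1-\rho$ in place of
$\eta$ and $\rho$. By (\ref{E:mean}), both have mean one. For a finitely
supported law $\mu$ on paths, let $Z^\pm=\sum_\pi\mu(\pi)Z_\pi^\pm$. The next
lemma is a Chapman--Robbins inequality \cite{CR51}. Its strength is that $\mu$
is arbitrary.

\begin{lemma}\label{L:CR}
Let $\nu$ be the law of $\pi_0$ under $\mu$, and let $a:\Lambda\to\R$ be
finitely supported. Let $\cG=\cY_T$; if $\nu=\delta_0$, we also allow
$\cG=\cY_T\vee\cF_0'$. Then
\[
\langle a,\nu\rangle^2\le2\big(\Var Z^++\Var Z^-\big)\,
E[\Var(\langle a,\eta_0\rangle\,|\,\cG)].
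\]
\end{lemma}
Proof: Fix $\pi$ in the support of $\mu$, and put
\[
\Xi=\prod_{t=1}^T2\cdot\one\{\sigma_t(\pi_{t-1})=\pi_t\}\,
\frac{1-r_{t,\pi_t}}{1-p}.
\]
By (\ref{E:cond}), $Z_\pi^+=E[\rho^{-1}\eta_{0,\pi_0}\Xi\,|\,\eta,r]$, and
similarly for $Z_\pi^-$. Let $h$ be a bounded function of the record up to time
$T$ and of $(\eta_{0,x})_{x\ne\pi_0}$. On $\{\Xi\ne0\}$ the label started at
$\pi_0$ is not read. So $h\,\Xi$ does not depend on $\eta_{0,\pi_0}$, and
\[
E[Z_\pi^+h]=E[h\,\Xi]=E[Z_\pi^-h].
\]
The variable
$\xi=\langle a,\eta_0\rangle-E[\langle a,\eta_0\rangle\,|\,\cG]$ is the sum of
$a_{\pi_0}\eta_{0,\pi_0}$ and such an $h$. Thus
$E[(Z_\pi^+-Z_\pi^-)\xi]=a_{\pi_0}$. Average over $\pi$ and apply the Schwarz
inequality.
\QED

\section{Proofs}
From now on $d\ge2$. We first describe the motion of one label $X$. Let
$s_t=+1$ or $-1$ according as $X_t$ is the upper or the lower site of its gate
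in layer $t$. The $s_t$ are independent fair signs. Let $m_{t,i}$ be the $i$-th
coordinate of the midpoint of the first gate in direction $i$ that the label
enters after time $t$. Then $m_t$ is a function of $(t,X_t)$, and
\begin{equation}\label{E:walk}
|m_t-X_t|=1/2,\qquad m_t-m_{t-1}=s_te_{i(t)}.
\end{equation}
So the coordinates of $X$ are, up to a bounded error, independent simple random
walks. We use for them Donsker's theorem, the local limit theorem and the
Gaussian upper bound \cite{LL10}. There is no parity restriction, because the
two sites of a gate are equally likely. The same description holds for a label
followed backward in time.

We cut time into \emph{blocks} $[kn,(k+1)n]$, $0\le k<J$, where
\[
n=2db^2
\]
and $b$ is a large integer. Each coordinate makes $2b^2$ steps in a block. On
the torus we put $M=L/b$ and always assume
\begin{equation}\label{E:adm}
L\ge L_0(b),\qquad J\le\kappa M^d,
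\end{equation}
where $L_0(b)$ is large and $\kappa=\kappa(d)\in(0,1]$ is fixed in
Section \ref{S:supply}. On $\Z^d$ there is no condition on $J$, and we read
$1/M$ as $0$.

\subsection{Proof of Theorem \ref{T:main}}
A \emph{route} is a sequence $z=(z_k)$ in $\R^d$, or in $(\R/L\Z)^d$, such that
$z_0\in\Lambda$ and
\begin{equation}\label{E:route}
z_{k+1}-z_k\in Q(7be_1,b).
\end{equation}
Let $\cA_k$ be the event that a path stays in $Q(z_k,10b)$ during block $k$ and
ends this block in $Q(z_{k+1},b)$. Let $q_k(x)$ be the probability of $\cA_k$
for a label that is at $x$ at time $kn$. By Donsker's theorem and compactness,
there is $q=q(d)>0$ such that, for all large $b$,
\[
q_k(x)\ge q\quad\mbox{for all routes and all sites }x\in Q(z_k,b).
\]
Let $\mu_z$ be the law of the path which starts at $z_0$ and, in each block $k$,
moves as a label conditioned on $\cA_k$. It corresponds to the linear system
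\begin{equation}\label{E:zeta}
\zeta_0=\frac{\eta_{0,z_0}}{\rho}\,\delta_{z_0},\qquad
\zeta_{k+1}(y)=\sum_x\frac{\zeta_k(x)}{q_k(x)}
\sum_{\substack{\pi\in\cA_k\\ \pi:x\to y}}\ \prod_{t=kn+1}^{(k+1)n}
A_t(\pi_{t-1},\pi_t),
\end{equation}
where $\pi$ runs over path segments in block $k$. Indeed, the total mass
$W_k=\sum_y\zeta_k(y)$ satisfies $W_J=\sum_\pi\mu_z(\pi)Z_\pi^+$. The measure
$\zeta_k$ is carried by occupied sites of $Q(z_k,b)$.

Put $B_k=Q(z_k,11b)$. Objects attached to a second route $\tl z$ carry a tilde.
We set
\[
O=\{0\le k<J\ ;\ B_k\cap\tl B_k\ne\emptyset\},\qquad I=\#O.
\]
The following lemma says that two routes interact only where they meet, and that
even there the interaction is weak.

\begin{lemma}\label{L:two}
Let $\delta>0$. For every large enough $b$ there is $p_0>0$ such that, for
$p\le p_0$ and any two routes,
\[
E[W_J\tl W_J]=1\ \mbox{ if }I=0,\qquad
E[W_J\tl W_J]\le2\rho^{-2}(1+\delta)^I\ \mbox{ if }I\ge1.
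\]
\end{lemma}

We now choose the route at random, following the construction of \cite{HM98}.
Let $z_0$ have a finitely supported law $\nu$. Let $U_*$ and $U_{j,i}$,
$j,i\in\N$, be uniform on $[-1,1]^d$, independent of each other and of $z_0$.
Set
\begin{equation}\label{E:HM}
z_{k+1}-z_k=7be_1+\frac b8\Big(U_*+\sum_{j\ge0}2^{-j/4}
U_{j,\lfloor k/2^j\rfloor}\Big).
\end{equation}
Since $1+\sum_j2^{-j/4}<8$, this is a route. We write $\bP,\bE$ for two
independent routes $z,\tl z$ of this kind, and take $\mu=\bE\,\mu_z$ in
Lemma \ref{L:CR}. The \emph{replica overlap} at block $k$ is
\[
\cR_k=\bP(k\in O).
\]

\begin{lemma}\label{L:overlap}
There are $b$, $p_0>0$ and $C$, depending only on $d$ and $\rho$, such that for
all $p\le p_0$ and all $\nu$,
\[
\Var Z^++\Var Z^-\le C\sum_{k<J}\cR_k .
\]
\end{lemma}
Proof: Let $\cU_k$ be generated by $z_0$, $U_*$, the $U_{j,i}$ with $i2^j<k$,
and their counterparts for $\tl z$. Then $\{k\in O\}\in\cU_k$. The truncated
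Green function of the pair of routes is
\[
g_k=\sum_{k<l<J}\bP(l\in O\,|\,\cU_k).
\]
We claim that
\begin{description}
\item[1)] $g_k\le G$, for a constant $G\ge1$ that depends only on $d$, and not
on $b$.
\end{description}
For $l\ge1$, the interval $[k,k+l)$ contains a dyadic interval
$[i2^j,(i+1)2^j)$ with $2^j\ge l/4$. The variable $U_{j,i}$ is not among those
that generate $\cU_k$. It contributes $bhU_{j,i}$ to $z_{k+l}$, where
$h=2^{3j/4}/8$. The event $\{k+l\in O\}$ requires
$|z_{k+l}-\tl z_{k+l}|\le22b$, modulo $L$ on the torus. Conditioning on all the
other variables gives
\[
\bP(k+l\in O\,|\,\cU_k)\le\big(44(h^{-1}+M^{-1})\big)^d
\le C\big(l^{-3d/4}+M^{-d}\big).
\]
Since $3d/4>1$ and $J\le M^d$, this proves (1).

Take $\delta=1/(2G)$, and consider the two-replica functional
\[
\cS_k=(1+2\delta g_k)\,\Pi_k,\qquad
\Pi_k=\prod_{l\le k}\big(1+\delta\one\{l\in O\}\big).
\]
We have $g_k=\bE[g_{k+1}+\one\{k+1\in O\}\,|\,\cU_k]$. So the predictable part
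of the Doob decomposition of $\cS$ has increments
\[
\bE[\cS_{k+1}-\cS_k\,|\,\cU_k]
=\delta\,\Pi_k\,\bE\big[(2\delta g_{k+1}-1)\one\{k+1\in O\}\,\big|\,\cU_k\big],
\]
which are non-positive by (1). Hence
$\bE[\Pi_{J-1}\,|\,\cU_k]\le\cS_k\le2\Pi_k$. Applying this at the first element
of $O$, we obtain
\begin{description}
\item[2)] $\bE[(1+\delta)^I\,;\,I\ge1]\le2(1+\delta)\bP(I\ge1)
\le4\sum_{k<J}\cR_k$.
\end{description}
Choose $b$ and $p_0$ so that Lemma \ref{L:two} holds with this $\delta$ for both
densities $\rho$ and $1-\rho$. Then
\[
\Var Z^+=\bE\big[E[W_J\tl W_J]-1\big]\le8\rho^{-2}\sum_{k<J}\cR_k .
\]
The same bound with $1-\rho$ holds for $Z^-$, since $1-\eta$ is the same process
at density $1-\rho$.
\QED

\noindent{\it Proof of Theorem \ref{T:main}:}
Fix $b$ and $p_0$ as in Lemma \ref{L:overlap}. By Lemma \ref{L:CR}, for paths of
length $Jn$,
\begin{equation}\label{E:lower}
E[\Var(\langle a,\eta_0\rangle\,|\,\cG)]\ge
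c\,\langle a,\nu\rangle^2\Big/\sum_{k<J}\cR_k .
\end{equation}
Using only the randomness of $z_0$, or only that of $U_*$, we get respectively
\begin{equation}\label{E:R}
\cR_k\le(45b)^d\max_x\nu(x),\qquad
\cR_k\le(176/k)^d\quad(k\ge1,\ \Lambda=\Z^d).
\end{equation}

a) Take $a=\nu=\delta_0$ and $\cG=\cY_{Jn}\vee\cF_0'$. The second bound in
(\ref{E:R}) is summable. Let $J\to\infty$ and use martingale convergence.

b) Take $a\equiv1$, $\nu$ uniform on the torus and $J=\lceil T/n\rceil\le T$.
Condition (\ref{E:adm}) holds if $L$ is large and $T\le\kappa b^{-d}L^d$. By the
first bound in (\ref{E:R}), $\sum_{k<J}\cR_k\le CT/L^d$. Hence
$V_L(T)\ge V_L(Jn)\ge cL^d/T$.

c) Choose a cube $Q$ on which $f$ has constant sign and is bounded away from
zero. Take $a_x=f(x/\ell)$ and $\nu$ uniform on $\ell Q\cap\Z^d$, so that
$|\langle a,\nu\rangle|\ge c$. Use the first bound in (\ref{E:R}) for $k\le\ell$
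and the second for $k>\ell$. This gives $\sum_k\cR_k\le C\ell^{1-d}$, and we let
$J\to\infty$ in (\ref{E:lower}).
\QED

\subsection{Proof of Lemma \ref{L:two}}
Fix two routes. Two replicas that sit on the same particle can separate only
when it meets another one. The next lemma shows that a positive density of
particles nearby is enough to make them asymptotically independent.

\begin{lemma}\label{L:indep}
Let $\Lambda=\Z^d$. For each $b$, let $\eta_0$ be a deterministic configuration
and let $x,\tl x$ be occupied sites, such that $Q(x,34b)$ contains at least
$\rho b^d/10$ particles. Given $\eta$, let $X,\tl X$ be independent Markov chains
with kernels $K_t$, started at $x,\tl x$. Then, as $b\to\infty$,
\[
b^{-1}\big(X_{\lfloor nu\rfloor}-x,\ \tl X_{\lfloor nu\rfloor}-\tl x\big)_{0\le u\le1}
\]
converges in law to a pair of independent Brownian motions, with variance $2u$
in each coordinate.
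\end{lemma}

We need a supply of particles that does not depend on what happened along the
routes. Put
\[
\cD=\bigcup_{k<J}\big\{(t,x)\in\N\times\Lambda\ ;\ kn\le t<(k+1)n,\
x\in B_k\cup\tl B_k\big\}.
\]
A gate of layer $t$ is \emph{inner} if both its sites $x$ satisfy
$(t-1,x)\in\cD$. Let $\cF^{\rm out}$ be generated by the coins of all the other
gates. The trajectory of a label up to its first visit to $\cD$ is
$\cF^{\rm out}$-measurable.

For $k\in O$, let $\hat z_k$ be the one of $z_k,\tl z_k$ with the larger first
coordinate, with ties resolved in favor of $z_k$. On the torus we compare them
after lifting the routes to $\R^d$ so that $B_k$ meets $\tl B_k$. The set
\[
H_k=\Lambda\cap\big(\hat z_k+[10b,11b]\times[0,b]^{d-1}\big)
\]
lies at the front of $B_k\cup\tl B_k$ and has at least $b^d$ sites. Let $F_k$ be
the number of particles whose first visit to $\cD$ is in $\{kn\}\times H_k$. The
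set of \emph{bad} blocks is
\[
\cB=\{k\in O\ ;\ F_k<\rho b^d/10\}.
\]
It is $\cF_0\vee\cF^{\rm out}$-measurable, and $\{k\in\cB\}\in\cF_{kn}$.

\begin{lemma}\label{L:supply}
For every $A\subset O$, we have $P(A\subset\cB)\le\exp(-\rho b^d\,\#A/5)$.
\end{lemma}

\noindent{\it Proof of Lemma \ref{L:two}:}
Put $\Gamma=2q^{-2}$, and choose $\eps\in(0,1)$ with
$(1+\eps)^2\Gamma^\eps\le1+\delta$. Given $b$, choose $p_0$ with
$(1-p_0)^{-2n}\le1+\eps$. We claim that, for large $b$, the product
$\Theta_k=W_k\tl W_k$ satisfies:
\begin{description}
\item[1)] $\Theta_{k+1}\le\Gamma\Theta_k$ for every $k$;
\item[2)] $E[\Theta_{k+1}\,|\,\cF_{kn}\vee\cF^{\rm out}]=\Theta_k$ if
$k\notin O$;
\item[3)] $E[\Theta_{k+1}\,|\,\cF_{kn}]\le(1+\eps)^2\Theta_k$ on
$\{k\in O\setminus\cB\}$.
\end{description}
Claim (1) follows from (\ref{E:zeta}), $q_k\ge q$ and
$\sum_yA_t(x,y)\le(1-p)^{-1}$.

For (2), take $\pi\in\cA_k$ and $\tl\pi\in\tl\cA_k$ that start at occupied
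sites. They use only inner gates, and never the same gate. As long as the
previous factors are non-zero, $\pi_{t-1}$ and $\tl\pi_{t-1}$ are occupied.
Then, given $\cF_{t-1}\vee\cF^{\rm out}$, the factors $A_t(\pi_{t-1},\pi_t)$ and
$A_t(\tl\pi_{t-1},\tl\pi_t)$ are independent with mean $1/2$. So the product of
all the factors in the block has conditional mean $4^{-n}$. Since $\cA_k$
contains $2^nq_k(x)$ segments that start at $x$, (2) follows.

For (3), we bound $A_t$ by $K_t/(1-p)$ and get
\[
E[\Theta_{k+1}\,|\,\cF_{kn}]\le(1+\eps)\sum_{x,\tl x}\zeta_k(x)\tl\zeta_k(\tl x)
\frac{P(X\in\cA_k,\ \tl X\in\tl\cA_k\,|\,\cF_{kn})}{q_k(x)\,\tl q_k(\tl x)},
\]
where $X,\tl X$ are the two chains with kernels $K_t$, started from $x,\tl x$ at
time $kn$. If $L_0(b)$ is large, their law during the block is the same as on
$\Z^d$. For $k\in O\setminus\cB$, the configuration $\eta_{kn}$ has at least
$\rho b^d/10$ particles in $H_k\subset Q(x,34b)$, so Lemma \ref{L:indep} applies.

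It follows that the ratio in the last display is at most $1+\eps$ for large $b$,
uniformly in the data. Otherwise, take a sequence of counterexamples with
$b\to\infty$. Pass to a subsequence along which $(z_k-x)/b$, $(z_{k+1}-x)/b$ and
their counterparts for $\tl z$ converge. The limits of the events $\cA_k$ and
$\tl\cA_k$ have positive Wiener measure and negligible boundary. So the ratio
tends to $1$, a contradiction. This proves (3).

If $I=0$, then $z_0\ne\tl z_0$, and (2) gives $E[\Theta_J]=E[\Theta_0]=1$.
Suppose that $I\ge1$, and note that $\Theta_0\le\rho^{-2}$. By (1)--(3),
\[
\Theta_k\,(1+\eps)^{-2\#(O\cap[0,k))}\,\Gamma^{-\#(\cB\cap[0,k))}
\]
is an $(\cF_{kn})$-supermartingale. Therefore
\[
E[\Theta_J\,;\,\#\cB\le\eps I]\le\rho^{-2}\big((1+\eps)^2\Gamma^\eps\big)^I
\le\rho^{-2}(1+\delta)^I .
\]
By (1)--(2), $E[\Theta_J\,|\,\cF_0\vee\cF^{\rm out}]\le\rho^{-2}\Gamma^I$. Since
$\cB$ is measurable for this $\sigma$-field, Lemma \ref{L:supply} and a union
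bound over the subsets of $O$ give
\[
E[\Theta_J\,;\,\#\cB>\eps I]\le\rho^{-2}\big(2\Gamma e^{-\eps\rho b^d/5}\big)^I .
\]
For large $b$ this is at most $\rho^{-2}$. Adding the two bounds finishes the
proof.
\QED

\subsection{Proof of Lemma \ref{L:supply}}\label{S:supply}
We use the following version of Liggett's correlation inequality
\cite[Chapter VIII, Proposition 1.7]{Lig85}.

\begin{lemma}\label{L:neg}
Let the $\eta_{0,x}$ be independent, with arbitrary laws on $\{0,1\}$. Let
$D'\subset D$ be finite subsets of $\N\times\Lambda$, and let $F$ be the number
of particles whose first visit to $D$ is in $D'$. Then, with $0^0=1$,
\[
E[\lambda^F]\le\exp\big(-(1-\lambda)E[F]\big),\qquad0\le\lambda\le1 .
\]
\end{lemma}
Proof: Consider a label that is at $y$ at time $t$. Let $\alpha_t(y)$ be the
probability that its first visit to $D$ from time $t$ on is in $D'$, and let
$v_t(y)=1-(1-\lambda)\alpha_t(y)$. For $(t,y)\notin D$, the value $v_t(y)$ is
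the average of $v_{t+1}$ over the gate of layer $t+1$ that contains $y$.

Stop each particle, for the purpose of this count, at its first visit to $D$.
Take the product of the values of $v$ at the stopped particles' stopping points
and at the current positions of the others. This product is a supermartingale.
Indeed, distinct gates are independent, and a gate with one unstopped particle
preserves the mean. A gate with two of them turns $((v+v')/2)^2$ into $vv'$,
which is not larger. The final value of the product is $\lambda^F$. Its initial
mean is $\prod_x(1-(1-\lambda)\alpha_0(x)E[\eta_{0,x}])$, which is at most the
stated bound.
\QED

\noindent{\it Proof of Lemma \ref{L:supply}:}
Fix $k\in O$ and $y\in H_k$. Let $Y_t$ be the position at time $t\le kn$ of the
label that is at $y$ at time $kn$. It is enough to prove that
\begin{description}
\item[1)] $P\big((t,Y_t)\notin\cD\mbox{ for all }t<kn\big)\ge1/2$.
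\end{description}
Indeed, (1) gives $E[F]\ge\rho b^d\,\#A/2$ for $F=\sum_{k\in A}F_k$. By
Lemma \ref{L:neg} with $\lambda=e^{-1}$ and Markov's inequality,
\[
P(A\subset\cB)\le e^{\rho b^d\#A/10}E[e^{-F}]
\le\exp\Big(\rho b^d\,\#A\Big(\frac1{10}-\frac{1-e^{-1}}2\Big)\Big)
\le e^{-\rho b^d\#A/5}.
\]

To prove (1), lift $Y$ and the routes to $\R^d$ as in the definition of $H_k$.
Say that $t$ has \emph{lag} $j$ if $(k-j)n\le t<(k-j+1)n$, where $1\le j\le k$.
By (\ref{E:route}), the first coordinate of any point of
$B_{k-j}\cup\tl B_{k-j}$ is at most $y_1-(6j-1)b\le y_1-5jb$. To reach this set
at lag $j$, the simple random walk in (\ref{E:walk}) must go down by $4jb$
within $2jb^2$ steps. By Hoeffding's maximal inequality this has probability at
most $e^{-4j}$. Since $\sum_{j\ge1}e^{-4j}<1/4$, we have proved (1) on $\Z^d$.

On the torus we must also avoid the translates of these boxes by $Lv$,
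$v\in\Z^d\setminus\{0\}$. We show that for the route $z$ they are hit with
probability at most $1/8$. The same argument applies to $\tl z$, and (1) then
follows. The constants below depend only on $d$.

Put $w_j=(z_{k-j}-z_k)/b$. Suppose that $Y$ hits $B_{k-j}+Lv$ at lag $j$. By the
Markov property in reversed time, $Y_{(k-j)n}$ is then within distance $Cb$ of
this box with probability at least $1/2$. Since $|y-z_k|\le33b$, the Gaussian
upper bound shows that the hitting probability is at most
\begin{equation}\label{E:hit}
Cj^{-d/2}\exp\big(-|w_j+Mv|_2^2/(Cj)\big).
\end{equation}
For $j\le M/16$ we have $|w_j|\le M/2$. The sum of (\ref{E:hit}) over these $j$
and over $v\ne0$ is at most $CMe^{-M/C}$.

Split the remaining $j$ into ranges $[j_0,2j_0)$, where $j_0=2^aM/16$ with
$a\in\N$. In such a range, summing over one of $v_2,\dots,v_d$, together with
one factor $j^{-1/2}$, gives at most $C(j_0^{-1/2}+M^{-1})$. The first
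coordinates $w_{j,1}$ are at least $6$ apart and lie in an interval of length
$8j_0$. So any unit interval contains $w_{j,1}+Mv_1$ for at most $Cj_0/M$ pairs
$(j,v_1)$. The sum over $j$ and $v_1$, with the last factor $j^{-1/2}$, is thus
at most $Cj_0/M$. The range contributes at most
\[
C\,\frac{j_0}M\big(j_0^{-1/2}+M^{-1}\big)^{d-1}
\le C\Big(\frac{j_0^{(3-d)/2}}M+\frac{j_0}{M^d}\Big).
\]
Summing over $j_0\le J\le\kappa M^d$, we find the total bound
$C(\sqrt\kappa+M^{-1}\log M)$. It is less than $1/8$ if $\kappa=\kappa(d)$ is
small and $M$ is large. This fixes $\kappa$ in (\ref{E:adm}).
\QED

\subsection{Proof of Lemma \ref{L:indep}}
By (\ref{E:cond}), we may take $X$ to be the label started at $x$. We let
$\tl X$ follow the particle when its gate holds only one, and choose a site by
an additional fair coin when it holds two. Let $\cG_t$ be generated by all the
coins up to time $t$. Define $s_t,m_t$ and $\tl s_t,\tl m_t$ as in
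(\ref{E:walk}). Each of $s_t,\tl s_t$ is a fair sign given $\cG_{t-1}$.

Suppose that $X_{t-1}=\tl X_{t-1}$. We call the layer $t$ \emph{locked} if the
other site of their gate is empty, and a \emph{chance} if it is occupied. Then
\[
E[s_t\tl s_t\,|\,\cG_{t-1}]=\one\{t\mbox{ is locked}\}.
\]
We use the martingale functional central limit theorem
\cite[Theorem 7.1.4]{EK86}: martingales whose jumps tend to zero uniformly, and
whose predictable covariations converge in probability to those of a Brownian
motion, converge in law to that Brownian motion. Applied to
$b^{-1}(m-m_0,\tl m-\tl m_0)$, it reduces the lemma to
\begin{description}
\item[1)] $E[\#\{t\le n\ ;\ t\mbox{ is locked}\}]=o(b^2)$.
\end{description}

We first count the chances. The process $|m_t-\tl m_t|_1$ is a submartingale. At
a chance it starts from $0$ and has mean increment $1$. Hence
\begin{description}
\item[2)] $E[\#\{t\le2n\ ;\ t\mbox{ is a chance}\}]
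\le E|m_{2n}-m_0|_1+E|\tl m_{2n}-\tl m_0|_1\le4db$.
\end{description}
Put $h=\lfloor\sqrt b\rfloor$. Call $t$ \emph{lonely} if the gate of $X$ holds
only one particle in each of the layers $t,\dots,t+h$. If $t$ is locked and not
lonely, the two chains stay together until a chance occurs in $[t,t+h]$. By (2),
the expected number of such $t\le n$ is at most $4db(h+1)=o(b^2)$. So (1) will
follow once we show that, for each $\alpha\in(0,1)$,
\begin{description}
\item[3)] $\max_{\alpha n\le t\le n}P(t\mbox{ is lonely})\to0$ as $b\to\infty$.
\end{description}

Fix $R\ge1$ and put $a=\lceil\log b\rceil$. Let $\Omega_b$ be the event that,
for all times $u\in[\alpha n-1,2n]$ and all sites $y\in Q(x,Rb)$, the cube
$y+\{1,\dots,a\}^d$ contains a particle at time $u$. By the local limit theorem,
each particle started in $Q(x,34b)$ is at a given site of this cube at time $u$
with probability at least $cb^{-d}$, where $c=c(d,\alpha,R)$. The mean number of
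particles in the cube is therefore at least $c\rho a^d/10$. Lemma \ref{L:neg}
with $\lambda=0$ and a union bound give
\[
P(\Omega_b^c)\le Cb^{d+2}\exp\big(-c\rho(\log b)^d/10\big)\longrightarrow0,
\]
since $d\ge2$.

Suppose that at time $u$ there is a particle in $X_u+\{1,\dots,a\}^d$. This
particle and $X$ move independently until they first share a gate. By the local
limit theorem, two independent labels started from their positions would be at
the same site $2da^2$ layers later with probability at least $c'a^{-d}$. So,
given $\cG_u$, the two share a gate within these layers with at least that
probability. We apply this in consecutive windows of $2da^2$ layers, starting at
time $t-1$. For $\alpha n\le t\le n$, we get
\[
P(t\mbox{ is lonely})\le P(\Omega_b^c)+P\Big(\max_{u\le2n}|X_u-x|>Rb\Big)
+(1-c'a^{-d})^{\lfloor h/(2da^2)\rfloor}.
\]
The first and last terms tend to $0$ as $b\to\infty$. The middle one is at most
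$C/R^2$, by (\ref{E:walk}) and Doob's inequality. Letting $R\to\infty$ proves
(3), and hence the lemma.
\QED

\end{document}
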